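\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ch}{ch}

\title{On the classification of surfaces with $p_g=5$ and $q=4$}
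\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every minimal surface of general type with $p_g=5$ and $q=4$ has topological index zero, that is, $K^2=16$. Those which are not fibred over a curve of genus at least $2$ are exactly the Schoen surfaces, and the moduli space has three connected components. We also prove a Torelli theorem for Schoen surfaces and determine the image of their period map.
\end{abstract}

\section{Introduction}

On a smooth complex projective surface $S$, the wedge product of $1$-forms defines a map
$$
\psi_2:\bw^2H^0(S,\Omega^1_S)\longrightarrow H^0(S,\omega_S).
$$
By the theorem of Castelnuovo and de Franchis, its kernel contains a non-zero decomposable element exactly when $S$ has a \textit{fibration of higher base genus}, that is, a fibration over a curve of genus at least $2$. If $p_g=5$ and $q=4$, then $\psi_2$ cannot be injective. So either $S$ has such a fibration, or its Albanese image is a Lagrangian surface in an Abelian fourfold. Our aim is to classify the minimal surfaces of general type with these invariants.

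\medskip
Barja, Naranjo and Pirola \cite{BNP} proved that their topological index $\tau(S)=K_S^2-16$ is non-negative, so that $16\le K_S^2\le 18$, and they classified the fibred ones. (For Lagrangian surfaces in general the index can be negative \cite{BPS}.) The results of Causin and Pirola \cite{CP} exclude $K_S^2=18$. To our knowledge, the resulting alternative $K_S^2\in\{16,17\}$ (see the introduction of \cite{MPP}) was the best general statement available.

Non-fibred examples were found by Schoen \cite{Sc}. Let $C$ be a curve of genus $2$, embedded in its Jacobian $J$, and let $\Delta\subset J\times J$ be the diagonal. Schoen showed that
\begin{equation}\label{Y}
Y=(C\times C)\cup\Delta\subset J\times J
\end{equation}
deforms to smooth minimal surfaces of general type with $p_g=5$, $q=4$, $K^2=16$ and no fibration of higher base genus. These were studied further in \cite{CMR} and \cite{RRS}.

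\begin{definition}
A \textit{Schoen surface} is a smooth surface deformation equivalent to these smoothings of $Y$.
\end{definition}

We show that $K^2=17$ does not occur and that there are no other families.

\begin{theorem}\label{main}
Let $S$ be a minimal surface of general type with $p_g(S)=5$ and $q(S)=4$. Then
$$
K_S^2=16,\qquad \tau(S)=0,
$$
and exactly one of the following holds:
\begin{itemize}
\item[a)] $S=(C_1\times C_2)/\Z_2$, where $g(C_1)=g(C_2)=3$ and $\Z_2$ acts freely on each curve;
\item[b)] $S=(C_1\times C_2)/\Z_2$, where $g(C_1)=5$, $g(C_2)=2$, and $\Z_2$ acts freely on $C_1$ and with elliptic quotient on $C_2$;
\item[c)] $S$ is a Schoen surface.
\end{itemize}
The moduli space has three connected components. They are irreducible, of dimensions $6$, $8$ and $4$ respectively.
\end{theorem}

Cases a) and b) are the fibred surfaces of \cite{BNP}. In the remaining case we can describe the moduli completely. The homology class $s$ of $Y$ stays of Hodge type on a $4$-dimensional family $\{A_t\}_{t\in\cD}$ of Abelian fourfolds of Weil type for $\Q(\sqrt{-3})$ (see \cite{Sc}, \cite{vG} and section 7). We say that $(A_t,s)$ is \textit{of product type} if it is isomorphic to $(J\times J,[\Theta\times\Theta]+[\Delta])$ for some principally polarized Abelian surface $(J,\Theta)$.

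\begin{theorem}\label{torelli}
Consider the minimal surfaces $S$ of general type with $p_g=5$, $q=4$ and no fibration of higher base genus.
\begin{itemize}
\item[a)] The Albanese map of $S$ is an embedding, and $K_S$ is ample and base point free. There is a polarization $L$ of type $(1,1,3,3)$ on $\Alb(S)$ such that $3K_S$ is numerically equivalent to $2L_{|S}$.
\item[b)] The assignment $S\mapsto(\Alb(S),[S])$ is a bijection from the isomorphism classes of these surfaces to the isomorphism classes of pairs $(A_t,s)$, $t\in\cD$, which are not of product type.
\end{itemize}
\end{theorem}

This was the last open case in the classification of minimal surfaces of general type with $p_g=2q-3$. The case $q=3$ is settled in \cite{HP,Pi}, the case $q=5$ in \cite{MP,MPP}, and the case $q\ge6$ in \cite{MP} and the recent preprint of Du and Ling \cite{DL}. Together with these results, Theorem \ref{main} shows that the only such surfaces without a fibration of higher base genus are the symmetric squares of curves of genus $3$ and the Schoen surfaces.

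\medskip
Our proof uses the inequality $K_S^2\ge16$ of \cite{BNP}. For the opposite inequality we bound $h^{1,1}$ by means of the cup product, as in \cite{CP}; the new ingredient is a normal form for the class of $S$ in $\Alb(S)$. Chern classes of the Fourier--Mukai transform and of the derivative complex were used to constrain irregular varieties in \cite{PP,LP}, and the transform was used for classification in \cite{HP}. The surface $Y$ and the use of semiregularity in this setting are due to Schoen, who also found the Albanese embedding and the field $\Q(\sqrt{-3})$ for his examples. The link between deformations of a Lagrangian submanifold and the restriction map on $H^2$ goes back to Voisin \cite{Vo}.

\medskip
In section 3 we prove that $K_S^2=16$. Sections 4 and 5 determine the class of $S$ in its Albanese variety, first over $\R$ and then over $\Z$. In section 6 we show that $S$ is embedded and semiregular. Section 7 studies $Y$ as a point of a Hilbert scheme. In section 8 we degenerate $S$ to $Y$ and finish the proofs of both theorems.

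\section{Notation}

We work over $\C$. Numerical equivalence is written $\equiv$. Statements of \cite{BNP} are numbered as in its arXiv version.

\medskip
For an Abelian fourfold $A$ we put $\Lambda=H_1(A,\Z)$, $V=H^0(A,\Omega^1_A)$ and $U=V^*$, so that $\Lambda_\C=U\oplus\overline U$. We identify
$$
H_k(A,\Z)=\bw^k\Lambda=H^k(\widehat A,\Z),\qquad \bw^8\Lambda=\Z[A]=\Z,
$$
and write exterior products by juxtaposition. For surfaces $Z,Z'\subset A$, the integer $[Z][Z']$ is their intersection number, and also the degree of the difference map $Z\times Z'\to A$. A real class $s\in\bw^4\Lambda_\R$ of Hodge type is equivalent to the Hermitian form
$$
H(\sigma,\sigma')=\langle\sigma\overline{\sigma'},s\rangle\quad\text{on }\bw^2V.
$$
A real class $x\in U\otimes\overline U$ is \textit{positive} if $\langle iz\bar z,x\rangle>0$ for all $0\ne z\in V$.

\medskip
Let $z_1,\dots,z_4$ be a basis of $V$ with dual basis $u_1,\dots,u_4$. We set
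$$
\xi_j=iz_j\bar z_j,\qquad \omega=\sum\xi_j,\qquad \epsilon_j=-iu_j\bar u_j,\qquad \epsilon=\sum\epsilon_j.
$$
The basis is \textit{unimodular} if $\epsilon_1\epsilon_2\epsilon_3\epsilon_4=1$. We attach to it the following basis of $\bw^2V$:
\begin{equation}\label{sigma}
\begin{aligned}
\sqrt2\,\sigma_1&=z_1z_2+z_3z_4,&\qquad \sqrt2\,\sigma_6&=i(z_1z_2-z_3z_4),\\
\sqrt2\,\sigma_2&=z_1z_3+z_4z_2,& \sqrt2\,\sigma_3&=i(z_1z_3-z_4z_2),\\
\sqrt2\,\sigma_4&=z_1z_4+z_2z_3,& \sqrt2\,\sigma_5&=i(z_1z_4-z_2z_3).
\end{aligned}
\end{equation}
It is orthonormal for the symmetric form defined by $\sigma\sigma'=(\sigma,\sigma')z_1z_2z_3z_4$. In these bases, the action on $\bw^2V$ gives the usual surjections $SL(4,\C)\to SO(6,\C)$ and $SU(4)\to SO(6,\R)$.

\medskip
For a surface $S$ with $q=4$ we denote by $a:S\to A$ the Albanese map, and we put
$$
s=a_*[S]\in\bw^4\Lambda,\qquad \eta=\tfrac12a_*K_S\in\bw^2\Lambda_\Q .
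$$

\section{On the rank of the cup product when $q=4$}

In this section $S$ is any smooth projective surface with $q=4$, $\Ker\psi_2\ne0$ and no fibration of higher base genus. The projectivized kernel does not meet the Pl\"ucker quadric, so the kernel is spanned by one form $w$, and $w^2\ne0$. The Hermitian form $H(\sigma,\sigma')=\int_S\sigma\overline{\sigma'}$ is positive semidefinite with kernel $\C w$.

\begin{lemma}\label{takagi}
There is a unimodular basis of $V$ such that $\sigma_1,\dots,\sigma_6$ are orthogonal for $H$ and $\sigma_6\in\C w$.
\end{lemma}

\begin{proof}
Define $(\ ,\ )$ using any unimodular basis. On the orthogonal complement of $w$ for $(\ ,\ )$, this form is non-degenerate and $H$ is positive definite. By the Autonne--Takagi factorization of complex symmetric matrices, this complement has a basis which is orthonormal for $(\ ,\ )$ and orthogonal for $H$. Complete it by a multiple of $w$ of square $1$. For the right choice of sign, the resulting basis is the image of \eqref{sigma} under an element of $SO(6,\C)$, and this element comes from $SL(V)$.
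\end{proof}

Put $\lambda_k=H(\sigma_k,\sigma_k)$. Then $\lambda_1,\dots,\lambda_5>0$ and $\lambda_6=0$. Any permutation of the $\sigma_k$ can be realized, up to signs, by a special unitary change of the $z_j$.

\begin{proposition}\label{h11}
We have $h^{1,1}(S)\ge12$. If equality holds, then the map $a^*:H^{1,1}(A)\to H^{1,1}(S)$ is surjective, and the basis can be chosen so that
$$
(\lambda_1,\dots,\lambda_6)=\lambda\,(2,1,1,1,1,0),\qquad\lambda>0.
$$
\end{proposition}

\begin{proof}
We diagonalize the quadratic form $Q(x)=\int_Sa^*x^2$ on
$$
H^{1,1}(A,\R)\cong\R\omega\oplus\mathfrak{su}(4)\cong\R\omega\oplus\mathfrak{so}(6,\R).
$$
For $k<l$ let $x_{kl}$ span the line of infinitesimal rotations of the plane $\langle\sigma_k,\sigma_l\rangle$. Let $G\subset SU(4)$ be the preimage of the diagonal matrices in $SO(6,\R)$. It preserves $H$, hence $s$ and $Q$. It acts on $\omega$ and on the fifteen $x_{kl}$ by sixteen distinct characters with values $\pm1$. So these classes form an orthogonal basis for $Q$.

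We may take $x_{16}=\xi_1+\xi_2-\xi_3-\xi_4$. Since $\int_S\xi_j\xi_k=H(z_jz_k,z_jz_k)$, formulas \eqref{sigma} give $\int_S\xi_1\xi_2=\int_S\xi_3\xi_4=\frac12(\lambda_1+\lambda_6)$, and likewise for the other two rows. Writing $T=\sum\lambda_k$, we get $Q(\omega)=2T$ and $Q(x_{16})=4(\lambda_1+\lambda_6)-2T$. Permuting the $\sigma_k$, and scaling the $x_{kl}$ accordingly, we find
$$
Q(x_{kl})=4(\lambda_k+\lambda_l)-2T\qquad\text{for all }k<l.
$$
As $Q(\omega)>0$, the Hodge index theorem gives $\lambda_k+\lambda_l\le T/2$ for all $k\ne l$. Call $\{k,l\}$ \textit{extremal} if equality holds. The rank of $Q$ is $16$ minus the number of extremal pairs.

An extremal pair does not contain $6$: if $\lambda_k=T/2$, then $\lambda_k+\lambda_l>T/2$ for $l\ne k,6$. Two extremal pairs are not disjoint, for otherwise the two remaining $\lambda$'s would both vanish. So the extremal pairs are pairwise intersecting edges of a graph on $\{1,\dots,5\}$, and they form a triangle or a star. There are at most four of them, whence
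$$
h^{1,1}(S)\ge\dim a^*H^{1,1}(A)\ge\operatorname{rank}Q\ge12.
$$
If $h^{1,1}(S)=12$, then $a^*$ is surjective and we have a star with four edges, say with centre $1$. Then $\lambda_2=\dots=\lambda_5=\lambda$ and $\lambda_1+\lambda=3\lambda$.
\end{proof}

\begin{corollary}\label{sixteen}
Let $S$ be a minimal surface of general type with $p_g=5$ and $q=4$. Then $K_S^2=16$. If $S$ has no fibration of higher base genus, then $h^{1,1}(S)=12$, the map $a^*:H^2(A,\C)\to H^2(S,\C)$ is surjective, $a$ is finite and $K_S$ is ample.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.3]{BNP}, $K_S^2\ge16$, with equality if there is a fibration of higher base genus. Assume there is none. Noether's formula gives $K_S^2=28-h^{1,1}(S)$, so $K_S^2=16$ and equality holds in \ref{h11}. Since $\psi_2$ has rank $5$, all of $H^2(S,\C)$ comes from $A$. In particular an ample class does, so $a$ contracts no curve. Hence $S$ contains no rational curve, and $K_S$ is ample.
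\end{proof}

\section{The class of $S$ in its Albanese variety}

\noindent\textbf{Hypothesis:} In sections 4, 5 and 6, $S$ is a minimal surface of general type with $p_g=5$, $q=4$ and no fibration of higher base genus.

\medskip
In the basis of \ref{h11} we have
\begin{equation}\label{normal}
s=\lambda\left(\tfrac12\epsilon^2+\mu+\bar\mu\right),\qquad \mu=u_1u_2\bar u_3\bar u_4.
\end{equation}
Here $\epsilon^4=24$, $\epsilon\mu=0$ and $\mu\bar\mu=1$, so $s^2=8\lambda^2$. We shall compute $\lambda$ and $\eta$ from the Fourier--Mukai transform of $\cO_S$. The first task is to control the cohomology jump locus.

\begin{lemma}\label{multiple}
If $f:S\to B$ is a fibration over an elliptic curve, then the multiplicities of its multiple fibres are pairwise coprime.
\end{lemma}

\begin{proof}
Suppose that a prime $\ell$ divides the multiplicities of two multiple fibres $m_1D_1$ and $m_2D_2$. The Abelian subvariety $A'$ generated by differences of points of $a(D_1)$ has dimension at most $h^1(\cO_{D_1})=p_a(D_1)$. The map $S\to A/A'$ contracts a whole fibre, so it factors through $B$, and $\dim A/A'\le1$. Hence $p_a(D_1)\ge3$, and the genus $g$ of the general fibre satisfies $g-1=m_1(p_a(D_1)-1)\ge2\ell$.

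Let $B'\to B$ be a cyclic cover of degree $\ell$ branched exactly at $f(D_1)$ and $f(D_2)$, so that $g(B')=\ell$. The normalization $S'$ of $S\times_BB'$ is \'etale of degree $\ell$ over $S$. By \cite{Be1},
$$
2\ell=\chi(\cO_{S'})\ge(g(B')-1)(g-1)\ge2\ell(\ell-1),
$$
and the first inequality is strict unless $S'\to B'$ is locally trivial. So $\ell=2$ and $f$ is isotrivial. By \cite{Se}, $S$ is birational to a diagonal quotient $(C_1\times C_2)/G$ with $C_1/G=B$, and $q(S)=g(C_1/G)+g(C_2/G)$. Then $S$ maps onto the curve $C_2/G$ of genus $3$, against the hypothesis.
\end{proof}

\begin{proposition}\label{V1}
For every non-trivial $P\in\Pic^0(S)$ we have $H^1(S,P)=0$.
\end{proposition}

\begin{proof}
Suppose $h^1(P)=k>0$. Since $h^0(P)=0$ and $\chi(P)=2$, the cohomology of the line bundles near $P$ is computed by a complex $\cO^k\to\cO^{k+2}$ in degrees $1$ and $2$. The locus where this map drops rank has codimension at most $3$ at $P$. As $\dim\Pic^0(S)=4$, the locus $\{h^1\ne0\}$ has positive dimension. By Beauville's theorem \cite[\S\S1--2]{Be2}, this happens only if $S$ has a fibration of higher base genus, or a fibration over an elliptic curve whose multiplicities are not pairwise coprime. Both are excluded.
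\end{proof}

\begin{proposition}\label{FM}
The class $\eta$ is integral, and
$$
\eta^3=6\eta s,\qquad \eta^4=12s^2+120.
$$
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the pull-back to $S\times\widehat A$ of the Poincar\'e bundle, and let $\mathcal K$ be its derived direct image on $\widehat A$. We have $c_1(\mathcal P)=\sum e_i^*\otimes e_i$ for a basis $e_i$ of $\Lambda$. Therefore
$$
\tfrac12c_1(\mathcal P)^2=-\sum_{|I|=2}e_I^*\otimes e_I,\qquad \tfrac1{24}c_1(\mathcal P)^4=\sum_{|I|=4}e_I^*\otimes e_I,
$$
and Grothendieck--Riemann--Roch gives $\ch(\mathcal K)=2+\eta+s$. So $\eta=c_1(\mathcal K)$ is integral, and the total Chern class is $c(\mathcal K)=\exp(\eta-s)$.

Away from the origin, $\mathcal K$ is a vector bundle of rank $2$ placed in degree $2$, by \ref{V1}. Near the origin it is represented by a minimal complex $\cO\to\cO^4\to\cO^5$. Its differentials vanish at $0$, and their derivatives in the direction $v\in H^1(\cO_S)$ are the cup products
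\begin{equation}\label{der}
H^0(\cO_S)\xrightarrow{\ v\ }H^1(\cO_S)\xrightarrow{\ v\ }H^2(\cO_S)
\end{equation}
(see \cite{GL}). Since $\bar w$ is not decomposable, \eqref{der} is injective on the left and exact in the middle for every $v\ne0$.

Let $b$ be the blow-up of $\widehat A$ at $0$, with exceptional divisor $E$. Pull back the minimal complex and divide its differentials by the equation of $E$. Near $E$ we obtain a complex
$$
\cO(2E)\longrightarrow\cO(E)^4\longrightarrow\cO^5
$$
whose fibre at $[v]\in E$ is \eqref{der}. Thus $\mathcal G=\cO(E)^4/\cO(2E)$ is a rank $3$ subbundle of $\cO^5$ near $E$. It follows that the cohomology sheaves of $Lb^*\mathcal K$ are $\cO_E(E)$ in degree $1$ and, in degree $2$, a sheaf with torsion $\mathcal G_{|E}$ whose torsion-free quotient $\mathcal F$ is everywhere locally free of rank $2$. In the Grothendieck group,
$$
[\mathcal F]=b^*[\mathcal K]+[\cO_E(E)]-[\mathcal G_{|E}]=b^*[\mathcal K]+[\cO(2E)]-4[\cO(E)]+3[\cO].
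$$
Hence
$$
c(\mathcal F)=b^*\exp(\eta-s)\,\frac{1+2E}{(1+E)^4}=b^*\exp(\eta-s)\,(1-2E+2E^2-5E^4).
$$
The class $E$ annihilates pull-backs of positive degree, and $E^4=-1$. So the relations $c_3(\mathcal F)=c_4(\mathcal F)=0$ read
$$
\tfrac16\eta^3-\eta s=0,\qquad \tfrac1{24}\eta^4-\tfrac12\eta^2s+\tfrac12s^2+5=0.
$$
Substituting the first in the second gives the statement.
\end{proof}

\begin{theorem}\label{real}
In \eqref{normal} we have $\lambda=1$, and $\eta=\sqrt3\,\epsilon$. In particular $s^2=8$ and $\eta^4/24=9$. Moreover $\eta$ is the only positive class $x$ with $x^3=6xs$, so it is determined by $(A,s)$.
\end{theorem}

\begin{proof}
The argument is the usual one for uniqueness in Sinkhorn's matrix scaling theorem. Let $x$ be positive with $x^3=6xs$. After a unitary change of basis, $\epsilon=\sum\epsilon'_j$ and $x=\sum x_j\epsilon'_j$ with $x_1\ge\dots\ge x_4>0$. For $j\ne k$, the number $c_{jk}=s\epsilon'_j\epsilon'_k$ is the value of $H$ on a non-zero decomposable form, so $c_{jk}>0$. Multiply $\epsilon s=\frac\lambda2\epsilon^3$ by $\epsilon'_j$, and $6xs=x^3$ by $x_j\epsilon'_j$. We get
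$$
\sum_{k\ne j}c_{jk}=3\lambda,\qquad x_j\sum_{k\ne j}c_{jk}x_k=x_1x_2x_3x_4\qquad\text{for all }j.
$$
Consequently both inequalities in
$$
x_1\sum_{k\ne1}c_{1k}x_k\ \ge\ 3\lambda x_1x_4\ \ge\ x_4\sum_{k\ne4}c_{4k}x_k
$$
are equalities. So all the $x_j$ are equal, and $x=\sqrt{3\lambda}\,\epsilon$.

Since $K_S$ is ample, $\eta$ is positive, and \ref{FM} gives $\eta=\sqrt{3\lambda}\,\epsilon$. The second relation of \ref{FM} becomes $216\lambda^2=96\lambda^2+120$. Hence $\lambda=1$.
\end{proof}

\section{The lattice of the Albanese variety}

We now show that the triple $(\Lambda,\eta,s)$ does not depend on $S$. Let $\zeta=e^{2\pi i/3}$. For a $4$-tuple $\alpha=(\alpha_1,\dots,\alpha_4)$ of elements of $\Lambda_\C$, write $\vartheta(\alpha)=\alpha_1\alpha_2+\alpha_3\alpha_4$.

\begin{theorem}\label{lattice}
There is a basis $\alpha_1,\dots,\alpha_4,\beta_1,\dots,\beta_4$ of $\Lambda$ such that
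$$
\eta=\vartheta_1+\vartheta_2+\vartheta_3,\qquad s=\vartheta_1\vartheta_2+\tfrac12\vartheta_3^2,
$$
where $\vartheta_1=\vartheta(\alpha)$, $\vartheta_2=\vartheta(\beta)$ and $\vartheta_3=\vartheta(\alpha+\beta)$. Moreover the map
$$
\rho:\ \alpha_j\mapsto\beta_j,\quad\beta_j\mapsto-\alpha_j-\beta_j
$$
is induced by an automorphism of $A$.
\end{theorem}

\begin{proof}
Put $\delta=3\mu$ and $W=\langle u_1,u_2,\bar u_3,\bar u_4\rangle$. Then $\Lambda_\C=W\oplus\overline W$, $\delta$ spans $\bw^4W$, and $\delta\bar\delta=9$. By \ref{real},
\begin{equation}\label{nu}
\nu:=\delta+\bar\delta=3s-\tfrac12\eta^2\in\bw^4\Lambda .
\end{equation}
We regard $\eta$, $s$, $\delta$ and $\nu$ as alternating forms on $M=\Lambda^*$.

\medskip\noindent\textit{Step 1. An imaginary quadratic field acts.}
The contraction of $\nu$ with $m\in M_\C$ is decomposable if and only if $m$ annihilates $W$ or $\overline W$. So $\operatorname{Aut}(\C)$ permutes $\{W,\overline W\}$, and hence $\{\delta,\bar\delta\}$. Thus $W$ and $\delta$ are defined over an imaginary quadratic field $\K$. Let $c\in\K$ act by $c$ on $W$ and by $\bar c$ on $\overline W$. This action preserves $\Lambda_\Q$ and $U$. For the transposed action on $M_\Q$, the form $\delta$ is $\K$-multilinear with values in $\K$, and $\nu=\Tr\delta$. Since $\eta\in W\otimes\overline W$, we also have $\eta=\Tr h$ for a $\K$-valued skew-Hermitian form $h$. The formula $\eta=\sqrt3\,\epsilon$ shows that $ih$ has signature $(2,2)$.

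\medskip\noindent\textit{Step 2. $\K=\Q(\sqrt{-3})$, and $M$ is a $\Z[\zeta]$-module.}
Let $R$ be the ring of integers of $\K$ and $D$ its discriminant. Fix a prime $\ell$, write $R_\ell=R\otimes\Z_\ell=\Z_\ell[\theta]$, and put $M_\ell=M\otimes\Z_\ell$.

The free $R_\ell$-module $R_\ell M_\ell$ has a basis $e_1,\dots,e_4$ contained in $M_\ell$. If $R_\ell$ is local this follows from Nakayama's lemma. If $\ell$ splits, $M_\ell$ surjects onto both factors of $R_\ell M_\ell$, and we lift a basis of a common complement of the two kernels modulo $\ell$. With $N=\bigoplus\Z_\ell e_j$ we then have $M_\ell=N\oplus\theta N'$ for a sublattice $N'\subset N$ of finite index. By the theory of elementary divisors we may assume
$$
M_\ell=\bigoplus_j\Z_\ell[f_j\theta]\,e_j,\qquad f_1\mid f_2\mid f_3\mid f_4,
$$
where the $f_j$ are powers of $\ell$. If $x_j,y_j$ is the basis dual to $e_j,f_j\theta e_j$, then
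$$
\delta=c\prod_j(x_j+f_j\theta y_j),\qquad c=\delta(e_1,\dots,e_4).
$$
The traces of $c$ and of $f_1\theta c$ are values of $\nu$, so they lie in $\Z_\ell$. Hence $c=\gamma/(f_1\sqrt D)$ with $\gamma\in R_\ell$. Writing $\sim$ for equality up to a unit of $\Z_\ell$, the relation $\delta\bar\delta=9$ gives
\begin{equation}\label{nine}
9\sim\Nm(c)\,D^2f_1f_2f_3f_4\sim\Nm(\gamma)\,D\,(f_2/f_1)\,f_3f_4 .
\end{equation}
All the factors on the right are integral. So for $\ell\ne3$ the elements $D$, $f_j$ and $c$ are units. In particular $D=-3$.

Now let $\ell=3$ and $\theta=\sqrt{-3}$. By \eqref{nine}, $f_1=f_2=f_3=1$, and either $f_4=1$ and $c$ is a unit, or $f_4=3$ and $\gamma=\gamma_0+\gamma_1\sqrt{-3}$ is a unit. In the second case
$$
\nu\equiv2\bigl(\gamma_1x_1x_2x_3+\gamma_0(y_1x_2x_3+x_1y_2x_3+x_1x_2y_3)\bigr)x_4\pmod 3,
$$
with $\gamma_0$ a unit. The radical of this form, that is, the space of vectors whose contraction with it vanishes, has dimension $1$. On the other hand $\eta$ has Pfaffian $9$, so its radical modulo $3$ has dimension at least $2$. By \eqref{nu} it is contained in the radical of $\nu$. This contradiction shows that $f_4=1$.

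Thus $M$ is a free module of rank $4$ over $R=\Z[\zeta]$, and $\delta$ takes a unit value on any $R$-basis.

\medskip\noindent\textit{Step 3. The form $h$ is unimodular and hyperbolic.}
Modulo $3$, $\nu$ is now a non-zero multiple of $x_1x_2x_3x_4$, with radical $\sqrt{-3}M/3M$. By \eqref{nu} the same holds for $\eta^2$. An alternating $2$-form with non-zero square has the same radical as its square. Therefore $\eta(\sqrt{-3}M,M)\subset3\Z$. Since $R$ is the dual of $\frac1{\sqrt{-3}}R$ for the trace form, $h$ takes values in $R$ on $M$. From $81=\det\eta=3^4\Nm(\det h)$ we see that $h$ is unimodular.

The rational quadratic form $h(m,m)/\sqrt{-3}$ is indefinite in eight variables. By Meyer's theorem it has an isotropic vector $e_1\in M$, which we take primitive over $R$. Choose $e_2$ with $h(e_1,e_2)=1$. Replacing $e_2$ by $e_2+ce_1$ adds $c-\bar c$ to $h(e_2,e_2)\in\sqrt{-3}\,\Z$, so we can make $e_2$ isotropic. On the orthogonal complement of $e_1,e_2$ the form $h$ is unimodular, and the Hermitian form $h/\sqrt{-3}$ has signature $(1,1)$, hence determinant $-1/3$. Since $1/3$ is a norm from $\K$, this binary form is isotropic. Repeating the construction, we get a second hyperbolic pair $e_3,e_4$.

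\medskip\noindent\textit{Step 4. Conclusion.}
Let $\phi_j\in W$ be the $R$-linear coordinates for this basis. Then
$$
\eta=\phi_1\bar\phi_2+\bar\phi_1\phi_2+\phi_3\bar\phi_4+\bar\phi_3\phi_4,\qquad \delta=c\,\phi_1\phi_2\phi_3\phi_4,
$$
where $c$ is a unit of $R$. Multiplying all the $e_j$ by a power of $\zeta$, we may assume $c=\pm1$. By \eqref{nu}, $3s(e_1,\dots,e_4)=4+2c$, so $c=1$.

Write $\phi_j=\zeta\alpha_j-\bar\zeta\beta_j$, where the $\alpha_j,\beta_j$ form a basis of $\Lambda$. Then $\zeta$ acts as $\rho$. Expanding, we find $\eta=\vartheta_1+\vartheta_2+\vartheta_3$ and $\vartheta(\phi)=-(\zeta\vartheta_1+\bar\zeta\vartheta_2+\vartheta_3)$. Since $\delta=\frac12\vartheta(\phi)^2$, formula \eqref{nu} gives
\[
3s=\frac12\sum_{n=0}^2\bigl(\zeta^n\vartheta_1+\bar\zeta^n\vartheta_2+\vartheta_3\bigr)^2=3\vartheta_1\vartheta_2+\frac32\vartheta_3^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{L}
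The class $L=\sqrt3\,\omega$ is a polarization of type $(1,1,3,3)$ on $A$, and $3K_S\equiv2a^*L$. In particular $K_S$ has even degree on every curve of $S$.
\end{corollary}

\begin{proof}
By \ref{lattice}, $\eta$ is the tensor product of a unimodular alternating form of rank $4$ with $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$. Up to sign the matrix of $L$ is $3\eta^{-1}$, which is integral of type $(1,1,3,3)$. Contracting \eqref{normal} with $\omega$ gives $a_*a^*\omega=3\epsilon$. So $a_*(2a^*L)=6\eta=a_*(3K_S)$. Finally, $a_*$ is injective on $H_2(S,\Q)$ by \ref{sixteen}.
\end{proof}

\section{The Albanese map}

We use the following form of \cite[Theorem 3.4]{BNP}.

\begin{lemma}\label{ch2}
Let $\mathcal E\subset\Omega^1_S$ be a locally free subsheaf of rank $2$ containing the image of $V\otimes\cO_S$, and suppose that the quotient $\mathcal C$ of $\mathcal E$ by this image has finite length. Then $2\ch_2(\mathcal E)=\operatorname{length}\mathcal C$.
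\end{lemma}

\begin{proof}
Since $\psi_2(w)=0$, contraction with $w$ embeds $\mathcal E^*$ in the kernel of $V\otimes\cO_S\to\mathcal E$. Both sheaves are locally free of rank $2$ and have the same determinant, so they coincide. Now take $\ch_2$ in the exact sequence $0\to\mathcal E^*\to V\otimes\cO_S\to\mathcal E\to\mathcal C\to0$.
\end{proof}

\begin{proposition}\label{immersion}
The sheaf $\Omega^1_S$ is globally generated. So $a$ is unramified, and its normal bundle $\mathcal N$ is isomorphic to $\Omega^1_S$.
\end{proposition}

\begin{proof}
We have $\ch_2(\Omega^1_S)=\frac32\tau(S)=0$, and $\psi_2$ is surjective. By \ref{ch2} and its proof, it suffices to show that the fixed divisor $F$ of $|K_S|$ is zero.

Suppose $F\ne0$. Then $(K_S-F)^2\ge10$ by \cite[Proposition 8.1]{BNP}, and the Hodge index theorem gives $K_S(K_S-F)\ge13$, that is, $K_SF\le3$. Since $K_S$ has positive even degree on every curve, $F$ is reduced and irreducible with $K_SF=2$. Now $F^2$ is even, $F^2\le0$ by the index theorem, and $12+F^2\ge10$. By \cite[Proposition 8.2]{BNP} there is no effective divisor of square $0$ and canonical degree $2$ on $S$. So $F^2=-2$ and $p_a(F)=1$. As $S$ has no rational curves, $F$ is a smooth elliptic curve.

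The map $a_{|F}$ is not constant, so $V\otimes\cO_F\to\omega_F$ is surjective. The map $V\otimes\cO_F\to(\Omega^1_S)_{|F}$ has rank at most $1$ at every point. Its image is therefore a line subbundle complementary to the conormal bundle $\cO_F(-F)$. Let $\mathcal E$ be the kernel of the resulting surjection $\Omega^1_S\to\cO_F(-F)$. It is locally free with determinant $K_S-F$, and $V$ generates it outside the base points of $|K_S-F|$. But
$$
\ch_2(\mathcal E)=-\ch_2(\cO_F(-F))=\tfrac32F^2<0,
$$
which contradicts \ref{ch2}.
\end{proof}

\begin{proposition}\label{embedding}
The map $a$ is an embedding.
\end{proposition}

\begin{proof}
The map $d:S\times S\to A$, $d(x,y)=a(x)-a(y)$, has degree $s^2=8$. Each connected component of $d^{-1}(0)$ contributes to this degree the number of points of a general nearby fibre which lie close to it. This number is positive, because the finite map in the Stein factorization of $d$ is open. Since $a$ is unramified, the diagonal is open and closed in the scheme $d^{-1}(0)=S\times_AS$. By the excess intersection formula \cite[Theorem 6.3]{Fu}, it contributes $c_2(\mathcal N)=c_2(S)=8$. So there is no other component, and $a$ is injective.
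\end{proof}

Part a) of Theorem \ref{torelli} is now proved. Recall from \cite{Bl} that $S\subset A$ is \textit{semiregular} if the map $H^1(A,\Omega^3_A)\to H^1(S,\mathcal N^*\otimes\omega_S)$, induced by the natural surjection $(\Omega^3_A)_{|S}\to\mathcal N^*\otimes\omega_S$, is surjective.

\begin{proposition}\label{semireg}
The surface $S$ is semiregular in $A$.
\end{proposition}

\begin{proof}
Wedge product with $w$ is an isomorphism $\Omega^1_A\to\Omega^3_A$. Since $w$ vanishes on $S$, the composite surjection $(\Omega^1_A)_{|S}\to\mathcal N^*\otimes\omega_S$ kills $\mathcal N^*$. It therefore induces an isomorphism $\Omega^1_S\cong\mathcal N^*\otimes\omega_S$. This identifies the map above with the restriction $H^1(A,\Omega^1_A)\to H^1(S,\Omega^1_S)$, which is surjective by \ref{sixteen}.
\end{proof}

\section{The family of Weil type and Schoen's reducible surface}

Fix the lattice $\Lambda$ with the data $\eta$, $s$, $\rho$ of \ref{lattice}, and the corresponding $\delta$ and $L$. Let $\cD$ be the set of complex structures on $\Lambda_\R$ which commute with $\rho$ and for which $\eta$ is positive. The real automorphisms preserving $\rho$, $\eta$ and $\delta$ form a group $SU(2,2)$, which also fixes $s$, and
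$$
\cD\cong SU(2,2)/S(U(2)\times U(2))
$$
is a connected complex manifold of dimension $4$. It carries a family $\{A_t\}$ of Abelian fourfolds of Weil type polarized by $L$ (see \cite[\S5]{vG0}).

By \ref{lattice}, for every surface $S$ as in section 4 there is a $t\in\cD$ with $(\Alb(S),[S])\cong(A_t,s)$. Such surfaces exist by \cite{Sc}. By transitivity, the normal form \eqref{normal}, with $\lambda=1$ and $\eta=\sqrt3\,\epsilon$, then holds on every $A_t$.

By \ref{L}, the Hilbert polynomial of $S\subset A_t$ with respect to $L$ is
$$
p(n)=18n^2-12n+2.
$$
Let $\pi:\cH\to\cD$ be the relative Hilbert scheme of subschemes of the $A_t$ with Hilbert polynomial $p$ and fundamental $2$-cycle of class $s$. It is a complex space proper over $\cD$, since our family is pulled back from a projective family over a moduli space of polarized Abelian varieties with level structure.

\begin{example}
Let $(J,\Theta)$ be a principally polarized Abelian surface. Choose a basis $\alpha$ of $H_1(J,\Z)$ with $[\Theta]=\vartheta(\alpha)$, and let $\beta$ be its copy in the second factor of $J\times J$. Then $\vartheta_1,\vartheta_2,\vartheta_3$ are the classes of the copies of $\Theta$ in the two factors and in the diagonal. So $\eta$ is positive, $\rho$ is the automorphism $(x,y)\mapsto(-y,x-y)$, and $J\times J$ is one of the $A_t$. Here $s=[\Theta\times\Theta]+[\Delta]$.
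\end{example}

From now on we fix a curve $C$ of genus $2$ whose Jacobian $J$ has N\'eron--Severi group $\Z[C]$. Let $t_0\in\cD$ be the corresponding point, and let $Y\subset A_{t_0}$ be the surface \eqref{Y}.

\begin{proposition}\label{fibre}
The points of $\pi^{-1}(t_0)$ are exactly the translates of $Y$.
\end{proposition}

\begin{proof}
Let $\sum m_iZ_i$ be an effective cycle of class $s$ on $J\times J$. Denote by $p_1,p_2$ the projections and by $\sigma$ a non-zero $2$-form on $J$. The form $w=p_1^*\sigma-p_2^*\sigma$ vanishes on both components of $Y$. So $\langle w\bar w,s\rangle=0$, and $w$ vanishes on every $Z_i$.

Since $p_{1*}s=[J]$, exactly one component, say $Z_1$, dominates the first factor. It does so birationally, and $m_1=1$. Hence $Z_1$ is a translate of the graph of an endomorphism of $J$. On the other components $p_2^*\sigma=p_1^*\sigma=0$, so they are products of curves. Comparing K\"unneth components in $H_3(J)\otimes H_1(J)$, we see that the endomorphism is the identity. The other components therefore have total class $[C]\otimes[C]$. By the choice of $C$, there is just one of them, it has multiplicity one, and it is a translate of $C\times C$. Up to translation, the cycle is that of
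$$
Y_b=(C\times C)\cup\{(x,x+b):x\in J\}\qquad\text{for some }b\in J.
$$

We have $\langle L^2,s\rangle=36$ and $\langle L,\eta\rangle=12$. As $\rho$ fixes $L$ and permutes the $\vartheta_i$ cyclically, $\langle L,\vartheta_i\rangle=4$. So the Hilbert polynomials of the two components of $Y_b$ add up to $18n^2-8n+1$.

If $b\ne0$, the components meet in a finite scheme. The Hilbert polynomial of $Y_b$ then exceeds $p(n)$ for large $n$, so no member of $\cH$ contains $Y_b$. If $b=0$, they meet in the reduced diagonal curve $C$, whose Hilbert polynomial is $4n-1$. So $Y_0=Y$ has Hilbert polynomial $p$, and a member of $\cH$ containing $Y$ is equal to $Y$.
\end{proof}

\begin{proposition}\label{tangent}
The normal sheaf $\mathcal N_Y$ of $Y$ in $J\times J$ satisfies $h^0(\mathcal N_Y)=4$.
\end{proposition}

\begin{proof}
Near the double curve $C$ there are local coordinates with $\Delta=\{x_2=x_3=0\}$, $C\times C=\{x_1=x_3=0\}$ and $\mathcal I_Y=(x_1x_2,x_3)$. They show that
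$$
\mathcal N_\Delta\subset(\mathcal N_Y)_{|\Delta}\subset\mathcal N_\Delta(C).
$$
Let $\varphi:\mathcal I_Y\to\cO_Y$ be a global section of $\mathcal N_Y$. The bundle $\mathcal N_\Delta$ is trivial and $h^0(\cO_J(C))=1$, so $\varphi_{|\Delta}$ is a section of $\mathcal N_\Delta$. Locally this means that $\varphi(x_1x_2)$ vanishes on $C$. The same condition says that $\varphi_{|C\times C}$ is a section of $\mathcal N_{C\times C}=p_1^*\omega_C\oplus p_2^*\omega_C$. The sections of this bundle are exactly the infinitesimal translations, and they form a space of dimension $4$.

It remains to see that $\varphi_{|C\times C}=0$ implies $\varphi=0$. The section $\varphi_{|\Delta}$ is given by a constant vector $(v,0)$, with $v\in T_0J$. Since $\varphi(x_3)$ vanishes on $C$, this vector lies in $T\Delta+T(C\times C)$ at each point of $C$. So $v$ is tangent to $C\subset J$ everywhere, and $v=0$.
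\end{proof}

\section{Classification of the surfaces with $q=4$ and $p_g=5$}

\begin{proposition}\label{component}
There is an irreducible component $\cH'$ of $\cH$ such that $\pi:\cH'\to\cD$ is surjective and has the following property. If $S$ is a surface as in section 4, embedded in $A_t$ by an isomorphism $(\Alb(S),[S])\cong(A_t,s)$, then $\pi$ is a submersion at the point $S$, and the fibre $\cH'_t$ consists exactly of the translates of $S$.
\end{proposition}

\begin{proof}
By \ref{real} the isomorphism respects $\eta$, and hence $L$. So $S$ is a point of $\cH$.

Bloch's theorem \cite[Theorem 7.1]{Bl} says that a semiregular local complete intersection in a fibre of a smooth projective family extends over the formal neighbourhood of that point in the smooth base, provided its class stays of Hodge type. By \ref{semireg} this applies to $S$. By Artin approximation \cite{Ar}, $\pi$ has a local holomorphic section through $S$. Its translates fill a subset of dimension $8$. The tangent space of $\cH$ at $S$ has dimension at most $h^0(\mathcal N)+\dim\cD=8$. So $\cH$ is smooth of dimension $8$ at $S$, and $\pi$ is a submersion there.

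Let $\cH'$ be the irreducible component through $S$. Its image in $\cD$ is a closed analytic subset with non-empty interior, hence all of $\cD$. Since the $A_t$ are connected, $\cH'$ is stable under translations. By \ref{fibre}, it contains the whole of $\pi^{-1}(t_0)$. By \ref{tangent}, the tangent space of $\cH$ at each point of this fibre has dimension at most $8$. So $\cH$ is smooth along the fibre, and $\pi$ is a submersion there. In particular $\cH'$ is the only component through $Y$, and it does not depend on $S$.

Over a neighbourhood of $t_0$, the map $\cH'\to\cD$ is a proper submersion with connected fibres. The finite part of its Stein factorization therefore has degree $1$. Since $\cD$ is normal, all the fibres $\cH'_t$ are connected. The translates of $S$ form a compact subset of $\cH'_t$. This subset is also open, because $\cH'_t$ is smooth of dimension $4$ along it. So it is the whole fibre.
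\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equality $K_S^2=16$ is \ref{sixteen}. By \cite[Theorem 7.3]{BNP}, the surfaces with a fibration of higher base genus are those in a) and b), and they form irreducible families of dimensions $6$ and $8$. The dimension of $\Ker\psi_2$ is $2$ in case a), $3$ in case b), and $1$ if there is no such fibration. It is a Hodge number of the kernel of $\bw^2H^1(S,\Q)\to H^2(S,\Q)$, so it is invariant under deformation.

Let $\cH^0\subset\cH'$ be the set of smooth surfaces. It is the complement of a proper analytic subset, hence irreducible. By \ref{component}, all the surfaces without a fibration of higher base genus occur in $\cH^0$, including those constructed by Schoen. By deformation invariance no others occur. So these surfaces are exactly the Schoen surfaces, and they form an irreducible connected component of the moduli space. Over each point of the open set $\pi(\cH^0)\subset\cD$ there is one isomorphism class, and each class occurs over countably many points. Hence this component has dimension $4$.
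\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
Part a) was proved in sections 3 to 6. The map in b) is injective by \ref{component}. A pair of product type is not in its image, since the first projection $S\to J$ would have degree $1$. It remains to show that every $(A_t,s)$ is either in the image or of product type.

Take a member of $\cH'_t$, with fundamental cycle $\sum m_iZ_i$. Let $\widetilde Z_i$ be a desingularization of $Z_i$. Let $H_i$ be the Hermitian form of $[Z_i]$ and $r_i\ge1$ its rank, which is the rank of $\bw^2V\to H^0(\omega_{\widetilde Z_i})$. The form $H=\sum m_iH_i$ has rank $5$, and its kernel is spanned by a non-degenerate form $w$, which vanishes on every $Z_i$. In a semistable degeneration, the geometric genera of the components of the special fibre add up to at most that of the general fibre (see \cite{Mo}). Applying semistable reduction to an arc in $\cH'$ with general point in $\cH^0$, we get
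$$
5\le\sum r_i\le\sum p_g(\widetilde Z_i)\le5.
$$
So $r_i=p_g(\widetilde Z_i)$ and $\sum r_i=5$. In particular some $r_i$ is odd.

\medskip\noindent\textit{Case 1. Some $r_i$ is $3$ or $5$.}
The form $w$ is non-zero on every Abelian threefold in $A_t$, so a component lying in a translate of a proper Abelian subvariety has rank at most $2$. Hence $Z_i$ generates $A_t$, and $q(\widetilde Z_i)\ge4$. Moreover $\widetilde Z_i$ is of general type. Otherwise, by Ueno's theorem, $Z_i$ would be tangent to a non-zero constant vector field, and the contraction of $w$ with this field would be a non-zero $1$-form vanishing on $Z_i$.

The inequality $p_g\ge2q-4$ of \cite{Be1} now gives $r_i=5$ and $q(\widetilde Z_i)=4$. So $Z_i$ is the only component. The minimal model $S$ of $\widetilde Z_i$ has $\Ker\psi_2=\C w$, so it is a surface as in section 4. If $n$ is the degree of the isogeny $\Alb(S)\to A_t$, then \ref{real} gives $8=s^2=8nm_i^2$. Hence $n=m_i=1$, and $(A_t,s)\cong(\Alb(S),[S])$.

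\medskip\noindent\textit{Case 2. Some $r_i$ is $1$.}
A component has rank $1$ exactly when its Gauss map is constant, that is, when it is a translate of an Abelian surface $B$. Let $m$ be the multiplicity of such a component. Write $[B]=\kappa\bar\kappa$ with $\kappa\in\bw^2U$ decomposable, and put $\kappa_k=\langle\sigma_k,\kappa\rangle$. Then $\kappa_6=0$ and $\sum\kappa_k^2=0$. So the numbers
$$
x=m|\kappa_1|^2,\qquad y=m\sum_{k=2}^5|\kappa_k|^2
$$
satisfy $x\le y$. On $\bw^2V/\C w$ we have $H=\operatorname{diag}(2,1,1,1,1)$. Subtracting the contribution of this component leaves a form of rank at most $4$, and the vanishing of its determinant reads $x/2+y=1$. Hence $x\le2/3$ and
\begin{equation}\label{Bs}
m[B]s=2x+y=1+\tfrac32x\in\{1,2\}.
\end{equation}

We claim that $[B]s=2$ for some Abelian component. Suppose instead that $[B]s=1$ for all of them, and fix one. The cycle has degree $1$ over $A_t/B$. So exactly one component dominates $A_t/B$, and it does so birationally. It is a translate of an Abelian surface $B'$ with $A_t=B\times B'$. Since $[B']s=1$, the component we fixed has multiplicity $1$, and no other component dominates $A_t/B'$. Every remaining component is thus a product of a curve in $B$ and a curve in $B'$. The form $w$ pairs $T_0B$ and $T_0B'$ perfectly and vanishes on this product, so both curves have constant tangent direction and are elliptic. Hence all the components are Abelian. There are five of them, and the argument just given shows that each has multiplicity $1$. Then $s^2=5$, which is false.

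So let $[B]s=2$. By \eqref{Bs}, $m=1$ and $x=y=2/3$. Multiplying $\kappa$ by a number of modulus $1$, we may assume $\kappa_1=i\sqrt{2/3}$. Then $\sum_{k=2}^5\kappa_k^2=\sum_{k=2}^5|\kappa_k|^2$, so $\kappa_2,\dots,\kappa_5$ are real. A real rotation of $\sigma_2,\dots,\sigma_5$ comes from $SU(4)$ and preserves the normal form of $\eta$ and $s$. We can therefore arrange that
$$
(\kappa_1,\dots,\kappa_6)=\sqrt{2/3}\,(i,1,0,0,0,0).
$$
The same applies to the component $\Delta$ of $Y\subset A_{t_0}$, for which $[\Delta]s=2$. Matching the two bases, we obtain an automorphism $g$ of $\Lambda_\R$ which carries the complex structure $t_0$ to $t$, fixes $\eta$ and $s$, and sends $[\Delta]$ to $[B]$. It has determinant $1$. It fixes $\delta+\bar\delta$, so $g\rho g^{-1}=\rho^{\pm1}$ by Step 1 of the proof of \ref{lattice}. Composing, if necessary, with the exchange of the factors of $J\times J$, we may assume that $g$ commutes with $\rho$.

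The homomorphism
$$
B\times B\longrightarrow A_t,\qquad (b_1,b_2)\longmapsto-\rho b_1-\rho^2b_2
$$
has degree $[\rho B][\rho^2B]=[\rho\Delta][\rho^2\Delta]=1$, because $\rho\Delta$ and $\rho^2\Delta$ are the two factors of $J\times J$. We use it to identify $A_t$ with $B\times B$. The class $\vartheta=g\vartheta_3\in H_2(B,\R)$ is positive on $B$ and satisfies $\frac12\vartheta^2=[B]$. Its copies in the two factors and in the diagonal are $g\vartheta_1$, $g\vartheta_2$ and $g\vartheta_3$, whose sum is $\eta$. The K\"unneth component of $\eta$ in $H_1(B)\otimes H_1(B)$ is therefore the alternating tensor $\vartheta$. So $\vartheta$ is integral, and it is the class of a principal polarization $\Theta$ on $B$. Finally
$$
s=gs=(g\vartheta_1)(g\vartheta_2)+\tfrac12(g\vartheta_3)^2
$$
is the sum of the classes of $\Theta\times\Theta$ and of the diagonal of $B\times B$. Thus $(A_t,s)$ is of product type.
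\end{proof}

\end{document}
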